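\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\newtheorem{defin}[lem]{Definition}
\newtheorem{assumption}[lem]{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ep}{\epsilon}
\newcommand{\TV}{d_{TV}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\re}{Re}

\title{How large must a portion of a lozenge tiling be to reveal its domain?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Observe a uniform lozenge tiling of a simply connected domain of diameter $N$, with general boundary heights, in a window of radius $\ell$ inside the liquid region. We prove that the law of the whole window is within total variation distance $\ell N^{-1/2+o(1)}$ of a translation invariant Gibbs measure. The exponent $1/2$ is the exact threshold wherever the limit shape is curved. For any boundary whose height stays close to a plane, the window can have radius $N^{1-o(1)}$.
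\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks how much a part of a random lozenge tiling knows about the domain in which it was sampled. Following Bannier and Laslier \cite{BL}, we phrase the question as a testing problem. Let $D_N$ be simply connected domains of diameter of order $N$ which converge after rescaling, together with their boundary heights. Suppose that the origin lies in the liquid region of the limit shape (see Section~\ref{sec:domains}). An observer is shown all the lozenges within distance $\ell$ of the origin and must decide whether they come from $D_N$ or from the whole plane.

Write $\nu_N^\ell$ for the law of this window in a uniform tiling of $D_N$. Write $\mu_p^\ell$ for its law under the ergodic Gibbs measure $\mu_p$, whose \emph{slope} $p=(p_0,p_1,p_2)$ lists the densities of the three lozenges. Our main result finds the size at which a test becomes possible.

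\begin{thm}\label{thm:main}
Let $p_N$ be the probabilities of the three lozenges at the origin in $D_N$, and fix $\ep\in(0,1/2)$.
\begin{enumerate}
\item For all $N$ large enough and all $\ell\geq1$,
\[
\TV(\nu_N^\ell,\mu_{p_N}^\ell)\leq \ell N^{-1/2+\ep}.
\]
\item If the Hessian of the limit shape at the origin is not zero and $\ell=N^{1/2+\ep}$, then $\TV(\nu_N^\ell,\mu_{q_N}^\ell)\to1$ for every sequence $q_N$ in a compact set of slopes with positive entries.
\end{enumerate}
\end{thm}

Thus a window containing $N^{1-\ep}$ lozenges remembers one thing about its domain, the slope, even if every microscopic detail is inspected. A window containing $N^{1+\ep}$ lozenges sees the curvature. The proof gives more when the surface is flatter: if the mean height is within $M$ of a plane, then $\sqrt N$ can be replaced by $N/\sqrt M$ (Theorem~\ref{thm:general}). Section~\ref{sec:extensions} applies this to planar boundary heights and to the comparison of two domains.

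\smallskip

Let us recall what is known. Cohn, Kenyon and Propp \cite{CKP} proved the existence of limit shapes and conjectured that the configuration in a \emph{fixed} window converges to the Gibbs measure of the local slope. For lozenges this was established in special families of domains \cite{Pet,Gor,Las17}, and then in general by Aggarwal \cite{Agg}. His theorem is the closest result to ours and is our starting point. Its proof couples the tiling with non-intersecting walks for a time much smaller than $\log\log N$, and gives no polynomial rate or window.

Finer results have required special boundaries. Kenyon obtained asymptotics of the inverse Kasteleyn matrix in Temperleyan domains \cite{Ken00} and in domains adapted to a given limit shape \cite{Ken08}. Through spanning trees, mesoscopic windows of Temperleyan domains are coupled with the whole plane in \cite{BLR}, and macroscopic windows of two such domains are shown to be uniformly absolutely continuous in \cite{BL}. For height fluctuations in polygons, see \cite{BGG,Hua}. We know of no earlier total variation bound in windows of polynomial size for general boundaries.

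\smallskip

Total variation matters because, as stressed in \cite{BL}, objects such as double dimer loops or the loops complementary to the dimers are sensitive to microscopic details. Convergence of the height function does not control them directly. Theorem~\ref{thm:main} transfers any statement about them, at scales up to $N^{1/2-\ep}$, from the plane to a general domain. We do not remove the factor $N^\ep$, and we do not prove the macroscopic absolute continuity of \cite{BL} for general boundaries.

The proof never looks at the boundary. We show that the inverse Kasteleyn matrix is close to its whole plane analogue, by induction from small to large scales. The induction closes because the matrix defines a \emph{positive} measure, which bounds its entries at distant points and yields a Liouville theorem. Several ingredients are borrowed. The use of a Liouville theorem to pass between scales comes from elliptic regularity, as in \cite{AL}. The splitting of the inverse Kasteleyn matrix into holomorphic and antiholomorphic parts goes back to \cite{Ken00} and is developed in \cite{CLR}. The equation for the slope is an approximate form of the complex Burgers equation \cite{KO}, and the free fermion formalism is classical \cite{LSM,OR}.

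\medskip

Section~\ref{sec:background} states our assumption and collects basic estimates. Section~\ref{sec:law} turns a bound on the kernel into a bound in total variation and into an approximate Markov property. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two parts of Theorem~\ref{thm:main}, and Section~\ref{sec:extensions} contains the extensions. Only Propositions~\ref{prop:TV} and~\ref{prop:markov} are used outside Section~\ref{sec:law}, so its proofs can be skipped at first.

\section{Assumptions and background}\label{sec:background}

\subsection{Domains and local limits}\label{sec:domains}

We see tilings as dimer configurations on the hexagonal lattice. Its vertices are $w(x)$ and $b(x)$ for $x\in\Z^2$, and the edge of type $j\in\{0,1,2\}$ at $x$ joins $w(x)$ to $b(x+e_j)$, where $e_0=0$. Let $n_j(x)$ indicate that this edge is present and put $n=(n_0,n_1,n_2)$. A \emph{domain} $D$ is the dual graph of a tileable, simply connected union of triangles. We identify a ball $B(x,r)$ with the vertices that it indexes, and the window of radius $\ell$ is $(n(x))_{x\in B(0,\ell)}$. Slopes always have positive entries summing to $1$.

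\begin{assumption}\label{ass}
There are $c_0>0$ and a $C^1$ slope field $\fp$ on $B(0,c_0)$ such that $B(0,c_0N)\subset D_N$ and, whenever $x_N/N\to x\in B(0,c_0)$, the configuration seen from $x_N$ converges locally in law to $\mu_{\fp(x)}$.
\end{assumption}

Suppose that $D_N/N$ converges to a set bounded by a piecewise smooth simple curve and that the rescaled boundary heights converge. Then there is a limit shape \cite{CKP}. Its liquid region, where the three densities are positive, is open, and the limit shape is smooth there \cite{DS}. The main theorem of \cite{Agg} states that the local limit at any liquid point is the Gibbs measure of the local slope. So Assumption~\ref{ass} holds around any liquid point, with $\fp$ an affine function of the gradient of the limit shape. We use nothing else about $D_N$.

Fix a closed ball $\cP$ of slopes centred at $\fp(0)$. Constants $c,C$ may change from line to line. They depend only on $\cP$ and on parameters declared fixed, such as $\ep$.

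\subsection{Kasteleyn matrix}

For $p\in\cP$ put
\[
\alpha_j=\frac{\sin\pi p_j}{\sin\pi p_0},\qquad \theta=\big(\pi(1-p_2),-\pi(1-p_1)\big),\qquad \lambda_j=\alpha_je^{i\theta\cdot e_j},
\]
so that $\lambda_0+\lambda_1+\lambda_2=0$. Giving weight $\alpha_j$ to the edges of type $j$ does not change the uniform measure on $D$. The weighted Kasteleyn matrix is $(Kf)(x)=\sum_j\alpha_jf(x+e_j)$. Let $A_p(y,x)$ be the entry at $(b(y),w(x))$ of the inverse of its restriction to $D$. With $\alpha^v=\alpha_1^{v_1}\alpha_2^{v_2}$, the product $\alpha^{y-x}A_p(y,x)$ does not depend on $p$. For distinct edges \cite{Ken97},
\begin{equation}\label{eq:det}
\E\prod_{a}n_{j_a}(x_a)=\det\big[\alpha_{j_a}A_p(x_a+e_{j_a},x_{a'})\big]_{a,a'}.
\end{equation}
Under $\mu_p$ the same formula holds with kernel $G_p(y-x)$ \cite{KOS}. With $m(\xi)=-(1+\alpha_1e^{i\xi})/\alpha_2$,
\begin{equation}\label{eq:G}
2\pi\alpha_2G_p(v)=
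\begin{cases}
\int_{\theta_1<|\xi|\leq\pi}e^{i\xi v_1}m(\xi)^{v_2-1}d\xi& v_2\geq1,\\[2pt]
-\int_{|\xi|<\theta_1}e^{i\xi v_1}m(\xi)^{v_2-1}d\xi& v_2\leq0.
\end{cases}
\end{equation}
Here $|m|>1$ exactly when $|\xi|<\theta_1$, and $|m|$ crosses $1$ with non-zero derivative. There is a similar formula with the two coordinates exchanged. Endpoint asymptotics give, uniformly on $\cP$,
\begin{equation}\label{eq:asymp}
G_p(v)=2\re\frac{e^{i\theta\cdot v}}{Z(v)}+O(|v|^{-2}),\qquad Z(v)=2\pi i(\lambda_1v_2-\lambda_2v_1).
\end{equation}
The operator $L_p=\lambda_1\partial_1+\lambda_2\partial_2$ is a non-zero multiple of $\bar\partial$ in the coordinate $Z$. Our main object is
\[
X_p(y,x)=A_p(y,x)-G_p(y-x).
\]
We omit the index $p$ when it is clear.

\begin{lem}\label{lem:slope}
If $|X_q|\leq M$ on $B(x,r)^2$ and $|p-q|\leq1/r$, then $|X_p|\leq C(M+|p-q|)$ there.
\end{lem}
\begin{proof}
By \eqref{eq:G}, $\alpha^vG_p(v)=\frac1{2\pi i}\int_{\lambda_1}^{\bar\lambda_1}z^{v_1-1}(-1-z)^{v_2-1}dz$. Changing the slope moves the endpoints by $O(|p-q|)$. For $|v|\leq2r$, the integrand on the added segments and the value of $\alpha^v$ for the slope $q$ are both $O(\alpha^v)$.
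\end{proof}

\begin{lem}\label{lem:base}
If the configuration in $D_N$ seen from $x_N$ converges locally to $\mu_p$, then $X_p(x_N+y,x_N+x)\to0$ for all fixed $x,y$.
\end{lem}
\begin{proof}
First let the two vertices lie on a zigzag line, and argue by induction on their distance. Adjacent vertices are covered by \eqref{eq:det}. In general, apply \eqref{eq:det} to the odd edges of the zigzag path joining them. The determinant is affine in the entry that we want, and all other entries involve closer vertices. The coefficient is, up to sign and weights, the probability of the even edges of the path. Its limit is positive, since by the Gibbs property $\mu_p$ gives positive probability to any finite set of parallel edges. So the entry converges to that of $G_p$.

Next, the relation $KX=0$ computes $X(\cdot,x)$ on a row from its values on the row below. Hence $X(\cdot,x)\to0$ on the half-plane $y_2\geq x_2$. The same holds on the two half-planes obtained by rotation about $w(x)$, and the three cover the plane.
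\end{proof}

\subsection{Discrete holomorphic functions}

Call a function $f$ on black vertices holomorphic if $Kf=0$, and one on white vertices holomorphic if $fK=0$. Inside $D$, the function $X$ is holomorphic in both variables.

\begin{lem}\label{lem:holo}
Fix $g\in(0,1)$. Let $X$ be any real function which is holomorphic in both variables on $B(x,s)^2$, with $s$ large, and let the mean of $|X|$ there be at most $M$. Then on $B(x,(1-g)s)^2$,
\[
X(y,y')=2\re\Big[e^{i\theta\cdot(y-y')}F(Z(y),Z(y'))+e^{i\theta\cdot(y+y')}Y(Z(y),Z(y'))\Big]+O(M/s).
\]
Here $F$ is holomorphic, $Y$ is holomorphic in its first variable and antiholomorphic in its second, and $|F|,|Y|\leq CM$. Similarly, a holomorphic function of one variable has the form $2\re[e^{\pm i\theta\cdot y}F(Z(y))]+O(M/s)$.
\end{lem}
\begin{proof}
Let $\chi$ be a smooth cutoff at scale $s$, supported in the ball and equal to $1$ on $B(x,(1-g/2)s)$. Then
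\begin{equation}\label{eq:cauchy}
\chi X\chi=GUG,\qquad U=K(\chi X\chi)K.
\end{equation}
By holomorphy, $U$ vanishes unless both variables are in the annulus where $\chi$ varies, and $\sum|U|\leq CMs^2$. Now insert \eqref{eq:asymp}.
\end{proof}

We record two consequences for a real holomorphic $f$ with $|f|\leq M$ on $B(x,s)$. By Cauchy's estimate, for $y,y+v\in B(x,(1-g)s)$,
\begin{equation}\label{eq:lip}
|f(y+v)-f(y)|\leq CM\big((1+|v|)/s+|e^{i\theta\cdot v}-1|\big).
\end{equation}
Also, $F$ is determined up to $O(M/s)$ by $f(y)$ and $f(y+e_1)$. So the two-constants theorem gives
\begin{equation}\label{eq:three}
|f|\leq\eta M\text{ on }B(x,gs)\quad\Longrightarrow\quad|f|\leq CM(\eta+1/s)^c\text{ on }B(x,(1-g)s).
\end{equation}

Let $J_p(t)=\sum_j\beta_jt_j$ be the complex linear form with $\sum\beta_j=0$, $\sum\beta_j\lambda_j=1$ and $\sum\beta_j\bar\lambda_j=0$. It is injective on real vectors with sum zero. In the setting of Lemma~\ref{lem:holo},
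\begin{equation}\label{eq:diag}
\sum_j\beta_j\alpha_jX(y+e_j,y)=F(Z(y),Z(y))+\text{oscillating terms}+O(M/s).
\end{equation}
The oscillating terms are smooth functions multiplied by $e^{\pm2i\theta\cdot y}$. By Poisson summation, their sums against smooth test functions are smaller than any power of the scale of the test function. The same is true of the error in replacing a smooth sum by an integral. We use both facts without comment.

\subsection{Good scales}

We fix a small $\delta>0$, depending only on $\cP$. In bounds of the form $C\delta$, the constant depends only on $\cP$.

\begin{defin}
A point $x\in\Z^2$ is \emph{$r$-good} if $B(x,r+1)\subset D$ and there is $q\in\cP$ such that $|X_q|\leq\delta/r$ on $B(x,r)^2$.
\end{defin}

\begin{lem}\label{lem:moments}
Let $x$ be $r$-good and $2\leq s\leq r/2$. For fixed $k$ and coefficients $|t_{j,y}|\leq1$,
\[
\Big\|\sum_{j}\sum_{y\in B(x,s)}t_{j,y}\big(n_j(y)-\E n_j(y)\big)\Big\|_{L^k}\leq Cs\sqrt{\log s}.
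\]
The same bound holds under $\mu_q$.
\end{lem}
\begin{proof}
Let $\mathcal K$ be the kernel in \eqref{eq:det}, restricted to these edges. Its entries are $O(1/(1+\text{distance}))$, so $\|\mathcal K\|_{HS}\leq Cs\sqrt{\log s}$. The $k$-th cumulant is a linear combination of traces $\operatorname{tr}(t^{k_1}\mathcal K\cdots t^{k_a}\mathcal K)$ with $a\leq k$ \cite{Sos}. Such a trace is $O(s^2)$ if $a=1$, and at most $\|\mathcal K\|_{HS}^a$ otherwise.
\end{proof}

\section{From the kernel to the law}\label{sec:law}

A window has exponentially many configurations, so an entrywise bound on $X$ does not obviously control its law. The main point of this section is that it does. We also need a bound on the monomer function $\Mon(y,x)$, the ratio of the weighted partition functions of $D\setminus\{b(y),w(x)\}$ and $D$.

\begin{prop}\label{prop:TV}
There is $c_1\in(0,1/2)$, depending only on $\cP$, with the following property. Fix $\ep>0$, let $R$ be large and let $1\leq\ell\leq R^{1-\ep}$. Suppose that $B(0,R+1)\subset D$ and that $|X_p|\leq\gamma/R$ on $B(0,R)^2$, with $\gamma\leq1$. Then the law $\nu^\ell$ of the window in $D$ satisfies
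\[
\TV(\nu^\ell,\mu_p^\ell)\leq C\gamma,\qquad\text{and}\qquad\sum_{x,y\in B(0,\ell)}\Mon(y,x)\leq C\ell^{4-c_1}.
\]
\end{prop}

The idea is to produce $X$ by inserting fermions on a single row below the window, where they act as bounded operators.

\subsection{Sources}

Put $H=\lfloor\ell\rfloor+3$. A \emph{white source} is a summable function $s=s^\circ+s^\bullet$ on white vertices, with $s^\circ$ supported on the row $x_2=-H-1$ and $s^\bullet$ supported in $B(0,\ell+2)$. Its norm is
\[
\|s\|=\|s^\circ\|_2+\ell\|s^\bullet\|_1.
\]
A \emph{black source} is defined in the same way, using the row $x_2=-H$.

\begin{lem}\label{lem:runge}
If $R/4\leq|x|\leq R$, there is a white source with $\|s\|\leq CR^{-1/2}$ and $(Gs)(y)=G(y-x)$ for all $y\in B(0,\ell+1)$. Likewise there is a black source with $\|s'\|\leq CR^{-1/2}$ and $(s'G)(y)=G(x-y)$ there.
\end{lem}
\begin{proof}
Let $E_\xi(y)=e^{i\xi y_1}m(\xi)^{y_2}$. Use \eqref{eq:G} if $|x_2|\geq|x_1|$, and the exchanged formula otherwise. Up to an error $O(e^{-cR})$, this writes $G(y-x)$ as two integrals $\int_0^{c}h(t)E_{\xi(t)}(y)dt$. In each, $|h(t)|\leq Ce^{-cRt}$, and the possibly complex number $\xi(t)$ is within $Ct$ of $\theta_1$ or $-\theta_1$. Taylor expansion to a fixed order $k_0$ gives
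\[
G(y-x)=\sum_{\pm}\sum_{k<k_0}t_k^\pm R^{-1-k}\,\partial_\xi^kE_\xi(y)\big|_{\xi=\pm\theta_1}+O\big(R^{-1}(\ell/R)^{k_0}\big),\qquad|t_k^\pm|\leq C.
\]
Choose smooth functions $\chi_k$ supported in $(0,1)$ with $\int\chi_k(t)t^jdt=k!\,1_{j=k}$ for $j<k_0$. Then $\int\chi_k(R(\xi-\theta_1))E_\xi\, d\xi$ equals $R^{-1-k}\partial^k_\xi E_\xi|_{\theta_1}$ up to the same error, and symmetrically at $-\theta_1$. Hence $G(y-x)$ is, up to that error, $\int h_1(\xi)E_\xi(y)d\xi$, where $h_1$ is smooth, bounded and supported in $\theta_1<|\xi|<\theta_1+1/R$.

By \eqref{eq:G}, this integral is $(Gs^\circ)(y)$ for the function $s^\circ$ with Fourier transform $2\pi\alpha_2m^{-H}h_1$. Since $H\leq R$, Parseval's identity gives $\|s^\circ\|_2\leq CR^{-1/2}$. Extend the remaining error by zero outside $B(0,\ell+1)$ and apply $K$ to it to obtain $s^\bullet$. Then $\ell\|s^\bullet\|_1\leq C\ell^3R^{-1}(\ell/R)^{k_0}$, which is at most $R^{-1/2}$ for $k_0$ large in terms of $\ep$. For black sources, use $E_\xi^{-1}$ and the arc $|\xi|<\theta_1$.
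\end{proof}

\subsection{Transfer matrix}

Let $W$ be the set of vertices of $B(0,\ell)$. Let $I\subset W$ be either empty or a pair of vertices of opposite colours. A \emph{pattern} with monomers $I$ is a set $\omega$ of disjoint edges, each meeting $W$, which cover $W\setminus I$ and avoid $I$. Let $\wt(\omega)$ be the product of their weights, and let $V=V(\omega)$ consist of $W$ and their endpoints. Write $G[V]$ for the minor matrix indexed by the black and white vertices of $V$. Given $k$ sources of each colour, set
\[
\Delta_V=\det\begin{pmatrix}G[V]&(Gs_j)_j\\(s_i'G)_i&(s_i'Gs_j)_{i,j}\end{pmatrix}.
\]

\begin{lem}\label{lem:fock}
If all sources have norm at most $1$, then
\[
|\det(s_i'Gs_j)|\leq C^k,\qquad\sum_{\omega:\,I=\emptyset}\wt(\omega)|\Delta_V|\leq C^k,\qquad\sum_{I\neq\emptyset}\sum_{\omega}\wt(\omega)|\Delta_V|\leq C^{k+1}\ell^{4-c_1}.
\]
\end{lem}
\begin{proof}
By continuity and multilinearity, we may assume that each source is either a finitely supported function on its bottom row with $\ell^2$ norm at most $1$, or a point mass of size $1/\ell$. We take the first coordinate modulo $L$ and let $L\to\infty$ with everything else fixed.

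\emph{Operators.} The state before a row is the set of its black vertices which are not matched downwards. States index the standard basis of the exterior algebra of $\mathbb C^{\Z/L\Z}$. Let $T$ be the exterior power of the convolution operator with symbol $-m(\xi)$, divided by $\prod_{\xi}\max(1,|m(\xi)|)$, where $\xi\in\frac{2\pi}L\Z$ modulo $2\pi$. Up to a common factor, its entries are signed sums of the weights of the ways to match one row. Removing a black vertex inserts an annihilation operator before its row. Removing a white vertex inserts $\alpha_2^{-1}$ times a creation operator after its row.

Let $\Omega$ be the normalised wedge product of the Fourier modes $|\xi|<\theta_1$. It is fixed by $T$ and $T^*$. The two-point functions of these insertions in the state $\Omega$ are Riemann sums for \eqref{eq:G}, up to a sign depending only on the rows. By Wick's theorem, $\pm\Delta_V$ is the limit of $\langle\Omega,Q\Omega'\rangle$. Here $\Omega'$ is obtained by applying the bottom sources to $\Omega$, and $Q$ is the product of the matrices $T$ for the rows $-H,\dots,H$, with insertions at $V$ and at the point sources. A smeared creation or annihilation operator has norm equal to the $\ell^2$ norm of its coefficients. So $\|\Omega'\|\leq C^k$.

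\emph{Removing the signs.} Let $T_+$ be the matrix $T$ with all its terms counted positively. Let $\sigma_x,\sigma_x^*$ be the entrywise absolute values of the annihilation and creation operators; they have norm $1$. The only signs in $T$ come from the edge which wraps around the row. So $T_+=T$ on states with an odd number of particles, while on the other states $T_+$ is built in the same way from antiperiodic modes. The Riemann sums of the continuous, piecewise smooth function $\log^+|m|$ over periodic and antiperiodic modes differ by $O(1/L)$. Hence $\|T_+\|\leq1+o(1)$. The vector $\Omega$ has an odd number of particles, and its entries are Vandermonde determinants which we may take positive.

Each entry of $Q$ is bounded by the normalised weight of the matchings of the strip with $V$ and the point sources removed. Multiply by $\wt(\omega)$ and sum over $\omega$. This gives the weight of matchings with only $I$ and the point sources removed, which is an entry of a product of operators $T_+$, $\sigma$ and $\alpha_2^{-1}\sigma^*$. Taking norms proves the second bound. The first is the same argument with $V$ empty. It also gives the third bound when there is a point source, because there are $O(\ell^4)$ choices of $I$ and the source has size $1/\ell$.

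\emph{Monomers.} Suppose that there is no point source. Fix the rows of the two monomers, in one of $O(\ell^2)$ ways, and sum over their positions. This inserts two sums of $O(\ell)$ operators. The lower one has norm $O(\ell)$. The adjoint of the upper one acts directly on $\Omega$, because $T_+^*\Omega=\Omega$. It therefore suffices to prove that, in the limit, $\langle\Omega,\sigma_0^*\sigma_d\Omega\rangle\leq Cd^{-2c_1}$ for $d\geq1$.

By the Jordan--Wigner transformation \cite{LSM}, this quantity is $\frac12|\det S|$, where
\[
S=\big[(2\Pi-1)(i,j+1)\big]_{0\leq i,j<d},\qquad\Pi(i,j)=\frac{\sin\theta_1(i-j)}{\pi(i-j)}.
\]
The operator $2\Pi-1$ is orthogonal, so its rows have norm $1$. Applying $t\leq e^{t-1}$ to the squared singular values of $S$ gives
\[
|\det S|^2\leq\exp\big(\|S\|_{HS}^2-d\big)\leq\exp\Big(-4\sum_{0\leq i<d<j}\Pi(i,j)^2\Big)\leq Cd^{-c}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:TV}]
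The set $V$ is connected and has even size, so every cycle of $D\setminus V$ encloses an even number of its vertices. Kasteleyn's theorem thus applies to $D\setminus V$. By Jacobi's identity, $|\det A[V]|$ is the ratio of the partition functions of $D\setminus V$ and $D$. Consequently $\wt(\omega)|\det A[V]|$ is the probability of $\omega$ when $I=\emptyset$, and its sum over $\omega$ is $\Mon(y,x)$ when $I=\{b(y),w(x)\}$. Under $\mu_p$, the probability of $\omega$ is $\wt(\omega)|\det G[V]|$.

By \eqref{eq:cauchy} and Lemma~\ref{lem:runge}, on $B(0,\ell+1)^2$ we can write
\[
X=\sum_at_a\,(Gs_a)\otimes(s_a'G),\qquad\|s_a\|,\|s'_a\|\leq1,\qquad\sum_a|t_a|\leq C\gamma.
\]
Expand $\det(G+X)[V]$ over subsets of the indices $a$. The empty set gives $\det G[V]$. A set of size $k$ gives $\pm\prod t_a$ times the determinant $\Delta_V$ with its lower right block replaced by zero. Write this zero block as the original block minus itself and expand again. We obtain at most $4^k$ terms, each the product of a minor of the block and a determinant $\Delta_V$ with fewer sources. Lemma~\ref{lem:fock} now gives
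\[
\sum_{\omega:\,I=\emptyset}\wt(\omega)\big|\det A[V]-\det G[V]\big|\leq\sum_{k\geq1}\frac{(C\gamma)^k}{k!}\leq C\gamma.
\]
In the same way, the sum of $\Mon$ is at most $C\ell^{4-c_1}e^{C\gamma}$.
\end{proof}

\subsection{Markov property}

The Laplacian of a Gaussian free field is independent of what happens at a distance. The monomer bound gives a discrete version of this fact.

\begin{prop}\label{prop:markov}
Fix $g>0$. Suppose that $B(x,r+1)\subset D$ and $|X_p|\leq1/r$ on $B(x,r)^2$, with $r$ large. Let $\psi$ be supported in $B(x,r/2)$, with $|\nabla^k\psi|\leq C_kr^{-k}$ for all $k$. If $|\Phi|\leq1$ and $\Phi$ depends only on edges at distance at least $gr$ from the support of $\psi$, then
\[
\Big|\E\Big[\Phi\sum_yL_p\psi(y)\,J_p(n(y)-p)\Big]\Big|\leq Cr^{-c_1/2}.
\]
\end{prop}
\begin{proof}
Let $\ell=r^{1-c_1/8}$. Split $\psi$ into $O((r/\ell)^2)$ pieces, each smooth at scale $\ell$ and supported in a ball $B(x',\ell/4)$. It is enough to bound the contribution of each piece by $C\ell^{-c_1}$.

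For $y,y'\in B(x',\ell)$, expand the cofactor defining $A(y,y')$ as a signed sum over matchings of $D\setminus\{b(y),w(y')\}$. Multiply each term by the value of $\Phi$ and call the result $A_\Phi(y,y')$. Then
\[
|A_\Phi|\leq\Mon,\qquad\alpha_jA_\Phi(y+e_j,y)=\E[n_j(y)\Phi].
\]
The identity between a matrix, its adjugate and its determinant is polynomial in the weights of the edges on which $\Phi$ depends. It can therefore be applied coefficient by coefficient, and gives $KA_\Phi=A_\Phi K=\E[\Phi]\,\mathrm{Id}$ inside the ball.

Thus $A_\Phi-\E[\Phi]G$ is holomorphic in both variables. By Proposition~\ref{prop:TV} with $R=r/4$, its mean modulus is $O(\ell^{-c_1})$. By \eqref{eq:diag}, $\E[\Phi J_p(n(y)-p)]$ is a holomorphic function of $Z(y)$, plus oscillating terms, plus $O(\ell^{-1-c_1})$. Sum against $L_p$ of the piece, whose $\ell^1$ norm is $O(\ell)$. The first two contributions are negligible, the first by integration by parts, and the third is $O(\ell^{-c_1})$.
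\end{proof}

\section{Upper bound on $\TV$}\label{sec:upper}

It remains to show that points are good up to scale $N^{1/2-\ep}$. Let $u=u_r$ be the function equal to $\E n(y)$ on the unit square centred at each $y\in\Z^2$, convolved with a smooth compactly supported probability density at scale $\sqrt r$. We call it the averaged slope. The key statement is the following induction step.

\begin{prop}\label{prop:step}
Fix $\ep\in(0,1/2)$ and let $r$ be large. Suppose that on $B(x,r^{1+\ep})$ every lattice point is $r$-good, $u\in\cP$ and $|\nabla u|\leq r^{-2-\ep}$. Then $x$ is $\frac54r$-good.
\end{prop}

We first show how to obtain the bound on $\nabla u$. Sections~\ref{sec:far} and~\ref{sec:liouville} prove the proposition, and Section~\ref{sec:induction} carries out the induction.

\subsection{Gradient of the slope}

Suppose that $r$ is large and that the lattice point nearest to $x$ is $r$-good with slope $q$. By \eqref{eq:det} and \eqref{eq:diag}, near $x$ the function $J_q(u-q)$ has two parts. One is holomorphic in $Z$ and is $O(\delta/r)$ on a ball of radius $r/2$. The other has $k$-th derivatives $O(r^{-2-k/2})$. Therefore $|u(x)-q|\leq C\delta/r$ and
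\begin{equation}\label{eq:burgers}
|\nabla u(x)|\leq Cr^{-2},\qquad|\nabla^2u(x)|\leq Cr^{-3},\qquad|(L_pJ_pu)(x)|\leq Cr^{-5/2}\quad\text{for }p=u(x).
\end{equation}
In the last bound, replacing $q$ by $p$ costs $O(r^{-3})$.

\begin{lem}\label{lem:rep}
Suppose that all lattice points of $B(x,s+1)$ are $r$-good, and that $u\in\cP$ and $|\nabla u|\leq\Gamma$ on $B(x,s)$. Then
\[
\nabla u(x)=s^{-3}\int k_{u(x)}\Big(\frac{y-x}s\Big)u(y)\,dy+O\big(s\Gamma^2+r^{-5/2}\log(2+s)\big),
\]
where $k_p$ is a smooth matrix-valued kernel with mean zero, supported in the unit ball and depending smoothly on $p$.
\end{lem}
\begin{proof}
Freeze $p=u(x)$ and consider $f=J_pu$ in the coordinate $z=Z(y-x)$. By \eqref{eq:burgers}, $|\bar\partial f(z)|\leq C\Gamma^2|z|+Cr^{-5/2}$, and $\bar\partial f$ is $Cr^{-3}$-Lipschitz. For a radial cutoff $\chi$ at scale $cs$, the Cauchy--Pompeiu formula gives
\[
\partial f(0)=-\frac1\pi\int\frac{f\,\bar\partial\chi}{z^2}-\frac1\pi\,\mathrm{p.v.}\!\int\frac{\chi\,\bar\partial f}{z^2}.
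\]
The first kernel has mean zero. The second integral is within the stated error: use the Lipschitz bound for $|z|\leq1$ and the other bound elsewhere. Finally, $\partial f(0)$ and $\bar\partial f(0)$ determine $\nabla u(x)$.
\end{proof}

\begin{lem}\label{lem:gradient}
There is $\eta_0>0$ such that the following holds for large $r$ and $\rho\geq r$. Suppose that all lattice points of $B(x,\rho+1)$ are $r$-good. Suppose also that on $B(x,2\rho)$ the triples $\E n(y)$ lie in $\cP$ and within $\eta_0$ of each other, and that the mean height is within $M$ of an affine function. Then
\[
|\nabla u(x)|\leq CM\rho^{-2}+Cr^{-5/2}\log\rho.
\]
\end{lem}
\begin{proof}
Let $y$ maximise $d^2\Gamma$, where $d=\rho-|y-x|$ and $\Gamma=|\nabla u(y)|$. Then $|\nabla u|\leq4\Gamma$ on $B(y,d/2)$. Apply Lemma~\ref{lem:rep} at $y$ with $s=\kappa\min(d,1/\Gamma)$. For a small constant $\kappa$, the error $O(s\Gamma^2)$ is at most $\Gamma/4$.

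The main term is at most $C\eta_0/s$. It is also at most $CM/s^2$, by summation by parts, since edge probabilities are increments of the mean height up to signs and constants. If $s=\kappa/\Gamma$, the first bound is at most $\Gamma/4$ for $\eta_0$ small. If $s=\kappa d$, we use the second. In both cases $d^2\Gamma\leq CM+C\rho^2r^{-5/2}\log\rho$, and $\rho^2|\nabla u(x)|\leq d^2\Gamma$.
\end{proof}

\subsection{Distant pairs}\label{sec:far}

We now assume the hypotheses of Proposition~\ref{prop:step}, with $x=0$, and use the slope $p=u(0)$ throughout. On $B(0,r^{1+\ep/2})$ we have $|u-p|\leq r^{-1-\ep/2}$. So Lemma~\ref{lem:slope} gives
\begin{equation}\label{eq:tube}
|X|\leq C\delta/r\quad\text{on }B(y,r)^2,\text{ for every lattice point }y\in B(0,r^{1+\ep/2}).
\end{equation}
In particular, in this region $X$ is controlled on pairs at distance at most $1.9r$. Holomorphy alone says nothing about more distant pairs, but positivity does.

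\begin{lem}\label{lem:far}
On $B(0,3r/2)^2$ we have $|X|\leq r^{-1+o(1)}$.
\end{lem}
\begin{proof}
For $s\in[1.5,1.7]$ let $M(s)=1+r\max_{B(0,sr)^2}|X|$. Consider $x,y\in B(0,sr)$ with $|x-y|\geq r$; closer pairs are covered by \eqref{eq:tube}. We choose three edges, and write $A_{ij}$ for the entry of $A$ between the black end of the $i$-th and the white end of the $j$-th.

The second edge is $w(x)b(x)$. The third is $w(x')b(x')$, with $x'$ within $O(1)$ of $(x+y)/2$. The first joins $b(y)$ to $w(y)$ or to $w(y-e_1)$. Thus $A_{12}=A(y,x)$. By \eqref{eq:asymp}, one of $|G(v)|$ and $|G(v+e_1)|$ is at least $c/|v|$ when $v$ is large. Since $\delta$ is small, \eqref{eq:tube} lets us choose $x'$ and then the first edge so that
\[
|A_{23}A_{31}|\geq c/r^2,\qquad|A_{13}A_{32}|\leq C/r^2.
\]
Up to bounded edge weights, the covariance of the first two edges and the joint cumulant of all three are
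\[
\cum_2=-A_{12}A_{21},\qquad\cum_3=A_{12}A_{23}A_{31}+A_{21}A_{13}A_{32}.
\]
Hence $A_{12}^2A_{23}A_{31}=A_{12}\cum_3+A_{13}A_{32}\cum_2$, and so
\begin{equation}\label{eq:cycle}
(r|A_{12}|)^2\leq C\,r|A_{12}|\cdot r^3|\cum_3|+Cr^2|\cum_2|.
\end{equation}
Cumulants of indicator variables are bounded, which gives the crude estimate $M(1.7)\leq Cr^3$.

We improve this by averaging. Fix a large integer $k$ and cut $[1.5,1.7]$ into $k$ equal intervals. By the crude estimate, one of them, $[s,s']$, satisfies $M(s')\leq Cr^{3/k}M(s)$. Put $\eta=r^{-7/k}$ and
\[
\mathcal S=\{v\in\Z^2:|v|\leq\eta r,\ |e^{i\theta\cdot v}-1|\leq\eta\}.
\]
By the pigeonhole principle, $|\mathcal S|\geq c\eta^3r^2$. Translate the three edges by arbitrary elements of $\mathcal S$. By \eqref{eq:lip}, $A_{12}$ and $A_{21}$ change by at most $C\eta M(s')/r$, and the other four entries by at most $C\eta/r$. So $\cum_2$ changes by at most $C\eta M(s')^2/r^2$, and $\cum_3$ by at most $C\eta M(s')/r^3$.

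On the other hand, by Lemma~\ref{lem:moments} the centred average of an edge indicator over its translates has $L^3$ norm at most $C\eta^{-2}\sqrt{\log r}/r$. This bounds the averages of the two cumulants over independent translations. Inserting these estimates in \eqref{eq:cycle} yields
\[
M(s)^2\leq C\eta M(s')^2+C\eta^{-6}(\log r)^{3/2}M(s').
\]
The first term on the right is $o(M(s)^2)$. Therefore $M(1.5)\leq M(s)\leq Cr^{45/k}(\log r)^{3/2}$, and $k$ was arbitrary.
\end{proof}

\subsection{A Liouville theorem}\label{sec:liouville}

We now show that $X$ is much smaller than \eqref{eq:tube} requires. In this subsection, $\approx$ means equality up to $O(r^{-c})$ for some $c=c(\ep)>0$, and $\D(z,t)$ is a disc.

Use the coordinate $z(y)=Z(y)/r'$. Here $r'$ is a small constant times $r$, chosen so that $z(B(0,r/4))$ contains $\D(0,20)$. Let $|z_0|\leq r^{\ep/4}$. Apply Lemma~\ref{lem:holo} around $z_0$, multiply $F$ and $Y$ by $r'$, and view them as functions of $z=z(y)$ and $z'=z(y')$. They are $O(\delta)$ on $\D(z_0,10)^2$. Put $a(z,z')=1+(z-z')F(z,z')$, which is close to $1$. For $|z-z'|\geq1/2$,
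\[
r'A(y,y')=2\re\Big[e^{i\theta\cdot(y-y')}\frac{a(z,z')}{z-z'}+e^{i\theta\cdot(y+y')}Y(z,z')\Big]+O(1/r).
\]
Fix a smooth radial probability density $\varphi$ supported in $\D(0,1/10)$, and define the random field
\[
J(z)=\frac{|\det Z|}{r'}\sum_y\varphi(z(y)-z)\,J_p\big(n(y)-\E n(y)\big).
\]
By Lemma~\ref{lem:moments}, all its moments are $r^{o(1)}$.

Take points of $\D(z_0,6)$ at mutual distances at least $1$, and write $a_{ij}=a(z_i,z_j)$. We compute cumulants by \eqref{eq:det}, discard the oscillating terms and use the mean value property. Up to $O(1/r)$, this gives
\begin{align}
\E[J(z_3)\overline{J(z_1)}]&=-Y(z_3,z_1)\overline{Y(z_1,z_3)},\label{eq:c1}\\
\E[J(z_3)J(z_1)]-\frac1{(z_3-z_1)^2}&=\frac{a_{31}a_{13}-1}{(z_3-z_1)^2},\label{eq:c2}\\
\E[J(z_3)J(z_1)J(z_2)]&=\frac{a_{31}a_{12}a_{23}-a_{32}a_{21}a_{13}}{(z_3-z_1)(z_1-z_2)(z_2-z_3)}.\label{eq:c3}
\end{align}
Fix $z_1,z_2\in\overline\D(z_0,2)$ with $|z_1-z_2|\geq1$. For any one of these identities, denote the left side by $\mathcal B(z_3)$ and the right side by $\Psi(z_3)$. The apparent poles cancel, so $\Psi$ is holomorphic and bounded on $\D(z_0,6)$. Put $\tau=\min(\ep,c_1)/8$.

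\begin{lem}\label{lem:constant}
If $|z_0|\leq r^\tau$, then $\Psi(z)\approx\mathcal B(z')$ for all $z\in\D(z_0,4)$ and all $z'$ with $6\leq|z'-z_0|\leq r^\tau$.
\end{lem}
\begin{proof}
Let $\Phi$ be the variable multiplying $J(z_3)$. The derivative $\bar\partial J(z)$ is a bounded multiple of a sum of the form in Proposition~\ref{prop:markov}, minus its mean. Apply that proposition to the constant $1$ and to $\Phi$ truncated at $r^{c_1/8}$, and bound the rest of $\Phi$ using its moments. For $4\leq|z-z_0|\leq r^{2\tau}$ we get
\[
|\bar\partial\mathcal B(z)|\leq Cr^{-3c_1/8},\qquad|\mathcal B(z)|\leq r^{o(1)}.
\]
On the annulus $4\leq|z-z_0|\leq6$ we have $\mathcal B=\Psi+O(1/r)$. So we can glue $\Psi$ to $\mathcal B$ there with a smooth cutoff, and the two bounds then hold on the whole disc $\D(z_0,r^{2\tau})$. By the Cauchy--Pompeiu formula, the glued function varies on $\D(z_0,r^\tau)$ by at most $r^{-\tau+o(1)}+Cr^{2\tau-3c_1/8}$.
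\end{proof}

\begin{lem}\label{lem:small}
There is a constant $g>0$ such that $|X|\leq Cr^{-1-c}$ on $B(0,gr)^2$.
\end{lem}
\begin{proof}
Let $k=\lfloor r^\tau/20\rfloor$ and $\Sigma=k^{-1}\sum_{j=1}^kJ(10j)$. Apply Lemma~\ref{lem:constant} to \eqref{eq:c1} with $z_0=z_1=z=10j$. For $i\neq j$ it gives
\[
\E[J(10i)\overline{J(10j)}]\approx-|Y(10j,10j)|^2\leq0.
\]
The diagonal terms contribute $r^{o(1)}/k$ to $\E|\Sigma|^2$. Since this variance is non-negative, $\E|\Sigma|^2\approx0$.

Now take $z_0=0$ and average Lemma~\ref{lem:constant} over $z'=10j$. By Cauchy--Schwarz, $\Psi\approx\E[\Sigma\Phi]\approx0$ on $\D(0,4)$ for all three identities. (The pole subtracted in \eqref{eq:c2} has average $O(1/k)$.)

From \eqref{eq:c1} we get $Y(z,z)\approx0$ for $|z|\leq2$. For $|\zeta|,|\zeta'|\leq1/4$, the function $t\mapsto Y(\zeta+t\zeta',\zeta+\bar t\zeta')$ is holomorphic and bounded for $|t|\leq2$, and it is $\approx0$ for real $t$. By the two-constants theorem it is $\approx0$ at $t=i$. Hence $Y\approx0$ on $\D(0,1/4)^2$.

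From \eqref{eq:c2} we get $a_{ij}a_{ji}\approx1$. So the two triple products in \eqref{eq:c3} have product $\approx1$ and difference $\approx0$. As $a$ is close to $1$, each is $\approx1$. Taking $z_2=2$ and $E(z)=a(z,2)$, we obtain
\[
a(z,z')\approx E(z)/E(z')\qquad\text{on }\D(0,1)^2.
\]
Differentiating in $z$ at $z=z'$ gives $F(z,z)\approx E'(z)/E(z)$ on $\D(0,1/2)$. But by \eqref{eq:diag},
\[
F(z(y),z(y))=r'J_p(u(y)-p)+O(r^{-1/2}),
\]
and this is $O(r^{-\ep})$ by the hypothesis on $\nabla u$. Thus $E'/E\approx0$ and $a\approx1$ on $\D(0,1/2)^2$. The maximum principle gives $F\approx0$ on $\D(0,1/4)^2$, and Lemma~\ref{lem:holo} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Combine Lemmas~\ref{lem:far} and~\ref{lem:small} by applying \eqref{eq:three} to one variable and then to the other. This gives $|X_p|\leq r^{-1-c}$ on $B(0,5r/4)^2$, which is less than $\delta/(5r/4)$ for large $r$.
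\end{proof}

\subsection{Induction on scales}\label{sec:induction}

\begin{thm}\label{thm:general}
Under Assumption~\ref{ass}, suppose that the mean height in $D_N$ is within $M_N$ of an affine function on $B(0,c_0N)$, where $1\leq M_N=O(N)$. Put $R_N=N/\sqrt{M_N}$. There is $c_2>0$ such that, for each $\ep\in(0,1/2)$ and all large $N$:
\begin{enumerate}
\item for some $r\in[R_N^{1-\ep},\frac54R_N^{1-\ep}]$, all lattice points of $B(0,c_2N)$ are $r$-good;
\item for all $\ell\geq1$, $\ \TV(\nu_N^\ell,\mu_{p_N}^\ell)\leq\ell N^\ep/R_N$.
\end{enumerate}
\end{thm}

Heights are Lipschitz, so some $M_N=O(N)$ is always admissible. This gives the first part of Theorem~\ref{thm:main}.

\begin{proof}
Assumption~\ref{ass} holds along every sequence $x_N$, so $\E n(y)-\fp(y/N)\to0$ uniformly on $B(0,c_0N/2)$. Choose $c_2<c_0/8$ so that, for large $N$, the triples $\E n(y)$ on $B(0,4c_2N)$ lie in $\cP$ and within $\eta_0$ of each other. Fix $r_0$ large in terms of $\ep$. By Lemma~\ref{lem:base} and the same uniformity, all lattice points of $B(0,2c_2N)$ are $r_0$-good for large $N$.

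Let $r=(5/4)^kr_0\leq R_N^{1-\ep}$, and suppose that all lattice points of $B(0,t)$ are $r$-good, where $c_2N\leq t\leq2c_2N$. Apply Lemma~\ref{lem:gradient} with $\rho=\min(r^3,N/\log^2N)$. We take $M=C\rho$ if $\rho=r^3$, and $M=M_N$ otherwise. On $B(0,t-\rho-1)$ this gives
\[
|\nabla u|\leq Cr^{-3}+CR_N^{-2}\log^4N+Cr^{-5/2}\log r\leq r^{-2-\ep},
\]
because $r^{2+\ep}\leq R_N^{2-\ep}$ and $R_N\geq c\sqrt N$. By Proposition~\ref{prop:step}, all lattice points of $B(0,t-\rho-1-r^{1+\ep})$ are $\frac54r$-good. There are $O(\log N)$ steps, and each reduces $t$ by $O(N/\log^2N)$. This proves the first claim.

For the second, $p_N$ is within $C\delta/r$ of the slope for which the origin is good. By Lemma~\ref{lem:slope}, $|X_{p_N}|\leq1/r$ on $B(0,r)^2$. If $R=\ell N^\ep$ is at most $r$, apply Proposition~\ref{prop:TV} with $\gamma=R/r$. We get
\[
\TV(\nu_N^\ell,\mu_{p_N}^\ell)\leq C\ell N^\ep/r\leq C\ell N^{2\ep}/R_N.
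\]
If $R>r$ this bound is trivial. Since $\ep$ is arbitrary, the claim follows.
\end{proof}

\section{Lower bound on $\TV$}\label{sec:lower}

We prove the second part of Theorem~\ref{thm:main}, whose hypothesis means $\nabla\fp(0)\neq0$. Enlarging the window can only increase the distance, so we may assume $\ep<1/10$. Take $r$ of order $N^{(1-\ep)/2}$ as in Theorem~\ref{thm:general}. Then $r^{-5/2}\log N=o(1/N)$.

\begin{lem}\label{lem:C1}
If $y_N=o(N)$, then $N\nabla u(y_N)\to\nabla\fp(0)$.
\end{lem}
\begin{proof}
Lemma~\ref{lem:gradient}, with $\rho$ of order $N$, gives $|\nabla u|\leq C/N$ on $B(0,c_2N/4)$. Apply Lemma~\ref{lem:rep} with $s=\kappa N$, for small $\kappa$. As $u(N\cdot)\to\fp$ uniformly, we find that $N\nabla u(Nx)$ is within $C\kappa+o(1)$ of a continuous function of $x$ which depends on $\kappa$ but not on $N$. So the functions $N\nabla u(N\cdot)$ are bounded and asymptotically equicontinuous near $0$. Their only possible uniform limit is $\nabla\fp$.
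\end{proof}

Let $\mathcal N(x)$ be obtained by smoothing $n$ as in the definition of $u$ and then averaging over $B(x,r/4)$. Choose a lattice vector $v$ with $\ell/4\leq|v|\leq\ell/2$ and $|\nabla\fp(0)v|\geq c\ell$. The statistic $\mathcal N(v)-\mathcal N(0)$ depends only on the window.

In $D_N$, Lemma~\ref{lem:C1} shows that its mean has size at least $c\ell/N=cN^{-1/2+\ep}$. Under $\mu_{q_N}$ its mean is zero, by translation invariance. Under both measures, Lemma~\ref{lem:moments} bounds its standard deviation by
\[
C\sqrt{\log r}/r=O\big(N^{-1/2+\ep/2}\sqrt{\log N}\big).
\]
(For $\mu_{q_N}$, that lemma is uniform on any compact set of slopes.) By Chebyshev's inequality the statistic separates the two laws with probability tending to $1$. \qed

\section{Extensions and generalisations}\label{sec:extensions}

\subsection{Planar boundary heights}

A fixed window has a Gibbs limit whenever the boundary height stays at bounded distance from a plane \cite{Las17}. We can now take the window to be nearly as large as the domain, with no Temperleyan structure.

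\begin{corollary}
Let $D_N$ have diameter $O(N)$ and satisfy Assumption~\ref{ass}. Suppose that its boundary height is within $N^{o(1)}$ of a plane of slope $p$. Then for every $\ep>0$ and large $N$,
\[
\TV(\nu_N^\ell,\mu_{p_N}^\ell)\leq\ell N^{-1+\ep}\qquad\text{for all }\ell\geq1.
\]
\end{corollary}
\begin{proof}
Under $\mu_p$, a height difference along a lattice line is a sine process count, hence a sum of independent Bernoulli variables with logarithmic variance. So the expected maximal distance between the height and the plane over $D_N$ is $N^{o(1)}$. The Gibbs property and the monotonicity of heights in their boundary values \cite{CKP} show that the mean height in $D_N$ is within $N^{o(1)}$ of the plane. Apply Theorem~\ref{thm:general}.
\end{proof}

\subsection{Comparing two domains}

Finally we return to the test between two domains considered in \cite{BL}. Below the scale $\sqrt N$, it can succeed only through the difference of the slopes.

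\begin{corollary}
Let $D_N$ and $\tilde D_N$ satisfy Assumption~\ref{ass}, with slopes $p_N$ and $\tilde p_N$ at the origin. For every $\ep>0$, all large $N$ and all $\ell\geq1$,
\[
\TV(\nu_N^\ell,\tilde\nu_N^\ell)\leq\ell N^\ep\big(N^{-1/2}+|p_N-\tilde p_N|\big).
\]
\end{corollary}
\begin{proof}
We may assume that the right side is less than $1$, so that $\tilde p_N\in\cP$. Put $R=\ell N^{\ep/4}$. By Theorem~\ref{thm:general} and Lemma~\ref{lem:slope}, the kernel of $D_N$ satisfies
\[
|X_{\tilde p_N}|\leq C\big(N^{-1/2+\ep/4}+|p_N-\tilde p_N|\big)\qquad\text{on }B(0,R)^2.
\]
Proposition~\ref{prop:TV} then compares $\nu_N^\ell$ with $\mu^\ell_{\tilde p_N}$, and Theorem~\ref{thm:main} compares $\tilde\nu_N^\ell$ with the same measure.
\end{proof}

\end{document}
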